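\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\barH}{\overline{H}}
\newcommand{\mm}{\overline{m}}
\newcommand{\bl}{\overline{\ell}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Square-root rates up to the flat spot]{Square-root rates in the stochastic homogenization of viscous Hamilton--Jacobi equations, uniformly up to the flat spot}
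\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider convex, possibly degenerate viscous Hamilton--Jacobi equations in a time-independent random medium with a finite range of dependence. We prove error estimates with the optimal exponent $1/2$, up to logarithms. They hold in every dimension, allow an arbitrary drift, and are uniform up to the minimum of the effective Hamiltonian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and informal statement of results}
We study the limit $\ep\to0$ in
\begin{equation}\label{e.VHJ}
u^\ep_t-\ep\tr\Big(A\Big(\frac x\ep\Big)D^2u^\ep\Big)+H\Big(Du^\ep,\frac x\ep\Big)=0\quad\text{in }\Rd\times(0,\infty),
\end{equation}
where $A\geq0$ and $H$ are stationary random fields and $H$ is convex and superlinear in the gradient. Under ergodicity, $u^\ep$ converges to the solution of a deterministic equation
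\begin{equation}\label{e.hom}
u_t+\barH(Du)=0 .
\end{equation}
See \cite{S,RT} for $A\equiv0$ and \cite{LS,KRV,AT2} for the viscous case.

For media with a finite range of dependence, algebraic rates were proved by Armstrong, Cardaliaguet and Souganidis \cite{ACS} when $A\equiv0$, and by Armstrong and Cardaliaguet \cite{AC} for general $A$. Both papers assume
\begin{equation}\label{e.imp}
H(p,y)\geq H(0,y)\qquad\text{and}\qquad\sup_yH(0,y)=0 .
\end{equation}
This excludes a random drift, as in $H=|p|^2-b(y)\cdot p$, and its removal is posed as a problem in \cite{AC}. Under \eqref{e.imp}, the main theorem of \cite{AC} bounds the error in the metric problem at level $\mu$ and distance $|y|$ by $\mu^{-2}|y|^{2/3}+\mu^{-4}|y|^{1/3}$, up to a logarithm. If also $H\geq c|p|^q$, where $q$ is the growth exponent, this leads to the rate $\ep^{1/(17+12q)}$ for \eqref{e.VHJ}.

We remove \eqref{e.imp} and obtain the optimal exponents. Let $\barH_*:=\min\barH$. Up to logarithms, and with constants independent of the law, we show the following.
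\begin{itemize}
\item The error in the metric problem is at most $(|y|/(\mu-\barH_*))^{1/2}$. Both powers are sharp.
\item For all Lipschitz data, $u^\ep\geq u-\ep^{1/2}$.
\item The reverse inequality always holds for a running minimum in time of $u^\ep$. It holds for $u^\ep$ itself if $H\geq\barH_*$, and so for every equation to which the rate $\ep^{1/(17+12q)}$ applies.
\end{itemize}
Some qualification in the last item is necessary, since on the flat spot $\{\barH=\barH_*\}$ the convergence can be arbitrarily slow \cite{ACS}.

Our closest predecessor is \cite{AC}, which builds on Sznitman's work on Poissonian potentials \cite{Sz} and on the arguments of Kesten \cite{K} and Zhang \cite{Z} in first passage percolation. In that model the exponent $1/2$ for the nonrandom error is due to Alexander \cite{A}; see also Tessera \cite{T}. Algebraic rates for quasilinear equations and geometric motions are proved in \cite{AC2,FI}. For periodic, uniformly viscous equations, Qian, Sprekeler, Tran and Yu \cite{QSTY} showed that $\ep^{1/2}$ is the optimal rate.

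\subsection{Hypotheses}
We keep the assumptions of \cite{AC} except \eqref{e.imp}. Fix $d\geq1$, $q>1$ and $\Lambda\geq1$. We assume $A=\frac12\Sigma^t\Sigma$, where
\[
\tfrac12|\Sigma(y)|^2\leq\Lambda,\qquad|\Sigma(y)-\Sigma(z)|\leq\Lambda|y-z| .
\]
The Hamiltonian is convex in $p$ and satisfies
\begin{gather*}
\Lambda^{-1}|p|^q-\Lambda\leq H(p,y)\leq\Lambda|p|^q+\Lambda,\qquad
|H(p,y)-H(p,z)|\leq\Lambda(|p|^q+1)|y-z|,\\
|H(p,y)-H(p',y)|\leq\Lambda(|p|+|p'|+1)^{q-1}|p-p'| .
\end{gather*}
Let $\F(O)$ be the $\sigma$-algebra generated by $\Sigma(y)$ and $H(p,y)$ for $y\in O$, $p\in\Rd$. The law $\P$ of $(\Sigma,H)$ is translation invariant, and $\F(O)$, $\F(O')$ are independent whenever $\dist(O,O')\geq1$. Differential inequalities are meant in the viscosity sense. We write
\[
\N[w]:=-\tr(A(y)D^2w)+H(Dw,y),\qquad\langle x\rangle:=(1+|x|^2)^{1/2}.
\]

\subsection{Quantitative homogenization of the metric problem}
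For $\mu\geq\barH_*$, set
\begin{align*}
m_\mu(y,0)&:=\sup\{w(y):\ w\in\mathrm{USC}(\Rd),\ \N[w]\leq\mu\text{ in }\Rd,\ w\leq0\text{ on }\overline B_1\},\\
\mm_\mu(y)&:=\max\{p\cdot y:\ \barH(p)\leq\mu\}.
\end{align*}

\begin{thm}\label{t.metric}
For each $\mu_0\geq1$ there is $C=C(d,q,\Lambda,\mu_0)$ with the following property. Let $\barH_*<\mu\leq\mu_0$, $y\in\Rd$ and $\tau:=2+|y|/(\mu-\barH_*)$. Then, for every $k\geq C\log\tau$,
\[
\P\big[\,|m_\mu(y,0)-\mm_\mu(y)|>Ck^{10}\sqrt\tau\,\big]\leq e^{-k}.
\]
\end{thm}

The scale $\sqrt\tau$ is attained in this class; see Section~\ref{ss.sharp}. We have not optimized the power of $k$, and we do not know whether the logarithms can be removed. Our tails are stretched exponential, while those of \cite{AC} are Gaussian. However, Theorem~\ref{t.metric} implies
\[
|\E[m_\mu(y,0)]-\mm_\mu(y)|\leq C\sqrt\tau\log^{10}\tau .
\]
Under \eqref{e.imp}, this can be used in place of the bias estimate of \cite{AC}. Their bound $\exp(-\mu^4\lambda^2/C|y|)$ for an error of size $\lambda$ then holds for all $\lambda\geq C(\sqrt\tau\log^{10}\tau+\mu^{-2})$.

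\subsection{Quantitative results on the approximate cell problem}
Let $v^\delta(\cdot,p)$ be the bounded solution of
\[
\delta v^\delta-\tr(A(y)D^2v^\delta)+H(p+Dv^\delta,y)=0\quad\text{in }\Rd .
\]

\begin{thm}\label{t.cell}
For each $\xi\geq1$ there is $C=C(d,q,\Lambda,\xi)$ such that, for $|p|\leq\xi$, $0<\delta\leq1$ and $k\geq C\log(2/\delta)$,
\[
\P\Big[\,\big|\max\{-\delta v^\delta(0,p),\barH_*\}-\barH(p)\big|>Ck^9\sqrt\delta\,\Big]\leq e^{-k}.
\]
\end{thm}

If $H\geq\barH_*$ almost surely, then $-\delta v^\delta\geq\barH_*$ and the maximum can be dropped. This covers \cite[Theorem 2]{AC}, where the exponent is $1/(7+6q)$.

\subsection{Quantitative results on the time dependent problem}
Let $u^\ep$ and $u$ solve \eqref{e.VHJ} and \eqref{e.hom} with the same initial datum $g$, and put
\[
\underline u^\ep(x,t):=\min_{0\leq s\leq t}\big(u^\ep(x,s)-(t-s)\barH_*\big)\leq u^\ep(x,t).
\]
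The same operation leaves $u$ unchanged.

\begin{thm}\label{t.time}
For each $\xi\geq1$ there is $C=C(d,q,\Lambda,\xi)$ with the following property. Let $0<\ep\leq1\leq T$ and $k\geq C\log(2T/\ep)$, and set $\rho:=Ck^{10}\sqrt{T\ep}$. With probability at least $1-e^{-k}$, the following hold in $B_T\times(0,T]$ for every bounded $\xi$-Lipschitz $g$.
\begin{enumerate}
\item[(i)] $|\underline u^\ep-u|\leq\rho$. In particular, $u^\ep\geq u-\rho$.
\item[(ii)] If $H\geq\barH_*$ almost surely, then $|u^\ep-u|\leq\rho$.
\item[(iii)] In general, $(\barH(Du)-\barH_*)\,|u^\ep-u|\leq\rho$ wherever $Du$ exists.
\end{enumerate}
\end{thm}

In control terms, $u^\ep-\underline u^\ep$ is the price of not being allowed to stop early. By (i), it is the only part of the error that can exceed the square-root scale.

\subsection{Outline of the paper}
Section~\ref{s.pre} collects deterministic tools. Section~\ref{s.fluc} bounds the fluctuations of an obstacle problem, assuming that there are subsolutions of size $h$ at level $\barH_*+K/h$. Section~\ref{s.gauge} shows that such subsolutions exist after a deterministic shift of the momentum. This is the substitute for \eqref{e.imp}. Theorems~\ref{t.cell}, \ref{t.time} and~\ref{t.metric} are proved in Sections~\ref{s.cell}, \ref{s.time} and~\ref{s.metric}.

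\section{Basic properties of subsolutions}\label{s.pre}

Subtracting a constant from $H$, \emph{we assume from now on that $\barH_*=0$}. Constants $C,c>0$ depend only on $(d,q,\Lambda)$ and on the bounds for $|p|$, $\mu$ and the Lipschitz constants in play. We use the following known results.

\begin{prop}[\cite{AT,AT2}]\label{p.known}
\begin{enumerate}
\item[(i)] We have $|\delta v^\delta|+|Dv^\delta|\leq C$, and $-\delta v^\delta(0,p)\to\barH(p)$ almost surely. The function $\barH$ is convex and has the same growth as $H$.
\item[(ii)] If $g$ is bounded and $|Dg|+|D^2g|\leq C$, then the solution of $u_t+\N[u]=0$ with datum $g$ is $C$-Lipschitz on $\Rd\times[0,\infty)$.
\item[(iii)] Almost surely, for $\mu\geq0$, the function $m_\mu(\cdot,0)$ satisfies $\N[m_\mu]\leq\mu$, has oscillation at most $C$ on unit balls, and has gradient at most $C$ outside $B_2$.
\end{enumerate}
\end{prop}

Apply (i) at a minimum point of $\barH$ and pass to a subsequential limit. Almost surely, this gives a $C$-Lipschitz function $w_*$ with
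\begin{equation}\label{e.wstar}
\N[w_*]\leq0\ \text{ in }\Rd,\qquad w_*(0)=0 .
\end{equation}

Suprema and locally uniform limits of equi-Lipschitz subsolutions are subsolutions. By stability, a maximal function defined through a differential inequality in an open set $O$ is upper semicontinuous in the coefficients on $O$, and hence $\F(O)$-measurable. Adding $\eta\langle x-z\rangle$, with $|\eta|\leq C$, to a $C$-Lipschitz function changes $\N$ by at most $C|\eta|$.

The first part of the next lemma is Krylov's shaking of the coefficients \cite{Kr}.

\begin{lem}\label{l.calc}
Let $w_1,\dots,w_N$ be $L$-Lipschitz, with $\N[w_i]\leq f_i$ in an open set $O$ and $f_i$ continuous.
\begin{enumerate}
\item[(i)] On compact subsets of $O$, $w_i$ is a uniform limit of smooth functions $w$ with $|Dw|\leq L$ and $\N[w]\leq f_i+o(1)$.
\item[(ii)] Let $\Phi\in C^2(\R^N)$ satisfy $\partial_i\Phi\geq0$ and $\sum_i\partial_i\Phi=1$. Then $w=\Phi(w_1,\dots,w_N)$ is $L$-Lipschitz and
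\[
\N[w]\leq\sum_i\partial_i\Phi\,f_i+C\sum_{i,j}|\partial_{ij}\Phi|\quad\text{in }O .
\]
\end{enumerate}
The same holds for $\partial_t+\N$, with $C$ involving only the spatial Lipschitz constant.
\end{lem}

\begin{proof}
The function $w^r(x):=\sup_{x'}(w_i(x')-|x-x'|^2/2r)$ is $L$-Lipschitz and semiconvex, and a maximizer satisfies $|x'-x|\leq2Lr$. Let a smooth $\varphi$ touch $w^r$ from above at $x$. The maximum principle for semicontinuous functions \cite[Theorem 3.2]{CIL} gives $(D\varphi(x),X)$ in the closed superjet of $w_i$ at $x'$ such that, for all $z$,
\[
\tr(A(x')X)-\tr(A(z)D^2\varphi(x))\leq Cr^{-1}|\Sigma(x')-\Sigma(z)|^2 .
\]
Hence, for almost every $x$ and all $|z-x|\leq r$,
\[
-\tr(A(z)D^2w^r(x))+H(Dw^r(x),z)\leq f_i(z)+o(1)\quad\text{as }r\to0 .
\]
Average in $x$ against a mollifier centered at $z$. Since $H$ is convex and the singular part of $D^2w^r$ is nonnegative, we get (i). For smooth functions, (ii) follows from the chain rule and convexity, and (i) gives the general case. For $\partial_t+\N$, treat $t$ as one more space variable.
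\end{proof}

We use three smooth versions of the minimum. Fix a concave $\Theta\in C^2(\R)$ with $\Theta(r)=r$ for $r\leq-1$ and $\Theta(r)=0$ for $r\geq1$, and set
\[
w\wedge_aw':=w'+a\,\Theta\big((w-w')/a\big).
\]
This lies between $\min(w,w')-a/2$ and $\min(w,w')$, and equals the minimum where $|w-w'|\geq a$. Its error term in Lemma~\ref{l.calc}(ii) is at most $C/a$.

The function $-\theta^{-1}\log\sum_ie^{-\theta w_i}$, used in the same way in \cite[Section 4]{AC}, is within $\theta^{-1}\log N$ of $\min_iw_i$. Its error term is at most $C\theta$.

Finally, let $u$ be a $C$-Lipschitz solution of $u_t+\N[u]=0$, let $\eta\geq0$, and set
\begin{equation}\label{e.U}
U(x,s):=-\frac1\theta\log\int_0^se^{-\theta(u(x,\sigma)+\eta\sigma)}\,d\sigma,\qquad\pi(\sigma):=e^{-\theta(u(x,\sigma)+\eta\sigma-U(x,s))} .
\end{equation}
Then $\partial_sU=-\pi(s)/\theta$. For a smooth subsolution $u$, the same computation gives
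\[
\N[U]\leq-\int_0^s\pi\,u_t\,d\sigma+C\theta=\eta+\frac{\pi(s)-\pi(0)}\theta+C\theta .
\]
By approximation, for each $s>0$,
\begin{equation}\label{e.Usub}
\N[U(\cdot,s)]\leq\eta+C\theta-\partial_sU(\cdot,s).
\end{equation}

We use the comparison principle in localized form. For Lipschitz functions $H$ may be truncated in $p$. One can then add multiples of $e^{c\delta\langle x-z\rangle}$ to a supersolution of an equation with discount $\delta=1/t$, or of $e^{\langle x-z\rangle+Cs}$ to a supersolution of the parabolic equation on $[0,t]$. Thus, if the two functions differ by at most a fixed power of $t$, they can be compared at $z$, with an error of at most $1$, using only the ball $B(z,Ct\log t)$ in the first case and $B(z,Ct)$ in the second.

\section{Estimating the fluctuations}\label{s.fluc}

\subsection{Statement and idea of the proof}
Fix $L\geq1$, an integer $R\geq2$, the cube $Q=Q_R:=[-R,R]^d$, an open set $O\subseteq\intr Q$, a number $\delta\in[1/R,1]$ and an $L$-Lipschitz function $g$ on $Q$. Call $w$ \emph{admissible} if
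\begin{equation}\label{e.adm}
w\text{ is $L$-Lipschitz on }Q,\qquad w\leq g,\qquad\N[w]\leq\delta(g-w)\ \text{ in }O .
\end{equation}
Let $V$ be the largest admissible function. Note that $V\geq\min g-C/\delta$.

Let $\G(Q,K,h_0)$ be the event that, for every $h\in[1,h_0]$, there is an $L$-Lipschitz $\phi_h$ on $Q$ with
\begin{equation}\label{e.gauge}
|\phi_h|\leq h,\qquad\N[\phi_h]\leq K/h\ \text{ in }\intr Q .
\end{equation}
Under \eqref{e.imp} one can take $\phi_h=0$.

\begin{prop}\label{p.fluc}
Let $K\geq1$ and $h_0:=\sqrt{K/\delta}$, and assume $\osc g\leq h_0^2$. For $y\in Q$ and $k\geq2+\log R$,
\[
\P\big[\,|V(y)-\E V(y)|>Ck^3h_0\,\big]\leq e^{-k}+R^C\,\P[\G(Q,K,h_0)^c].
\]
\end{prop}

As in \cite{Z,ACS,AC}, we reveal the medium inside a growing front. In \cite{AC} the error made by cutting the problem along a front is bounded for each front separately, and the bound degenerates at the critical level. We bound only the \emph{sum} of these errors, by averaging one subsolution per front.

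Subtracting $K/h_0$ from $H$ changes $V$ by at most $K/(\delta h_0)=h_0$. We make this change for the rest of the section. On $\G:=\G(Q,K,h_0)$ we then have \eqref{e.gauge} for all $h\geq1$, by taking $\phi_h=\phi_{h_0}$ for $h>h_0$.

\subsection{Exploring the environment}
Tile $Q$ by closed unit cubes. For a union $E$ of such cubes, let $\partial E$ be its boundary relative to $Q$, and let $E^+:=\{x\in Q:\dist(x,E)\leq2\}$. Define $V_E$ like $V$, with $O\cap\intr E$ in place of $O$. Then $V_E$ is $\F(E)$-measurable and nonincreasing in $E$, and $V\leq V_E\leq g$.

Start from $E_0=\emptyset$ and $s_0=\lfloor\min g\rfloor$. Given $(E_n,s_n)$, look for a cube not contained in $E_n$ that has a point $x$ with
\[
g(x)<s_n,\qquad\text{or}\qquad x\in E_n\ \text{ and }\ V_{E_n}(x)<s_n .
\]
If there is one, add the first such cube, in a fixed order, and keep the level. Otherwise keep the set and raise the level by one. After at most $CR^d$ steps the set is $Q$.

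Let $E^s$ be the set at the step at which the level goes from $s$ to $s+1$, and let $G(x):=\min\{s:x\in E^s\}$. The rule and the Lipschitz bound give
\begin{gather}
g\geq s\ \text{ on }Q\setminus E^s,\qquad V_{E^s}\geq s\ \text{ on }\partial E^s,\label{e.E1}\\
V\leq V_{E_m}\leq s_n+C\ \text{ on }E_n^+\quad\text{for all }m\geq n.\label{e.E2}
\end{gather}
Let $\F_n$ consist of the events whose intersection with each possible history $(E_j,s_j)_{j\leq n}$ belongs to the corresponding $\F(E_n)$. This is a filtration, $\F_0$ is trivial, and $(E_n,s_n)$ is adapted.

We next define an exterior problem. Put $K':=C_1K$, where $C_1\geq\Lambda$ is fixed in Lemma~\ref{l.barrier}. Let $W_{E,s}$ be the largest $L$-Lipschitz function $w$ on $Q$ such that
\begin{equation}\label{e.ext}
\begin{gathered}
s\leq w\leq\max(g,s),\qquad w=s\ \text{ on }E^+,\\
\N[w]\leq\delta(g-w)_++\frac{K'}{1+w-s}\quad\text{in }O .
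\end{gathered}
\end{equation}
The constant $s$ is a competitor. Set $b(E,s):=W_{E,s}(y)$ and $\beta(E,s):=\E\,b(E,s)$. The differential inequality is automatic in the interior of $E^+$, so $b(E,s)$ is independent of $\F(E)$. Summing over histories, we obtain
\begin{equation}\label{e.cond}
\E[b(E_n,s_n)\,|\,\F_n]=\beta(E_n,s_n).
\end{equation}

\begin{lem}\label{l.incr}
For every choice of the coefficients:
\begin{enumerate}
\item[(i)] $0\leq b(E,s+1)-b(E,s)\leq1$;
\item[(ii)] $-C\leq b(E',s)-b(E,s)\leq0$ if $E'$ is obtained from $E$ by adding a cube that meets $E\cup\{g<s\}$;
\item[(iii)] $b(E_n,s_n)\geq V(y)-C$.
\end{enumerate}
\end{lem}

\begin{proof}
The right side of the inequality in \eqref{e.ext} is nonincreasing in $w$ and nondecreasing in $s$. For (i), use the competitors $\max(W_{E,s},s+1)$ and $W_{E,s+1}-1$. In (ii) the upper bound is clear. Since $W_{E,s}=s$ at a point of the new cube, $\max(W_{E,s}-C,s)$ is a competitor for $(E',s)$. For (iii), use $\max(V-C,s_n)$ and \eqref{e.E2}.
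\end{proof}

\subsection{The total localization error}

\begin{lem}\label{l.barrier}
If $C_1$ is large, then on $\G$ we have $W_{E^s,s}-s\geq c(G-s)-C$ in $Q$ for all integers $s\geq s_0$.
\end{lem}

\begin{proof}
Let $j_0$ be a large constant. For $j\geq j_0$, set $a_j:=10^j$, $D_j:=E^{s+100a_j}$ and
\[
\psi_j:=\max\{V_{D_j}-s-50a_j,\ 2a_j+\phi_{a_j}\}.
\]
By \eqref{e.E1} and \eqref{e.E2},
\[
\psi_j\geq a_j\ \text{ in }Q,\qquad\psi_j\geq50a_j\ \text{ on }\partial D_j,\qquad\psi_{j+1}\leq30a_j\ \text{ on }D_j .
\]
In particular the sets $\partial D_j$ are disjoint. Also
\[
\N[\psi_j]\leq\delta(g-s-\psi_j)_++K/a_j\quad\text{in }O\cap\intr D_j .
\]
Define $w:=\psi_j\wedge_{a_j}\psi_{j+1}$ on the $j$th shell, which is $D_j\setminus D_{j-1}$ for $j>j_0$ and $D_{j_0}$ for $j=j_0$. Near $\partial D_j$ the formulas for the two adjacent shells both equal $\psi_{j+1}$. So $w$ is $L$-Lipschitz on $Q$. On the $j$th shell $a_j/2\leq w\leq30a_j$. Therefore $w\geq(G-s)/200$ and, by Lemma~\ref{l.calc},
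\[
\N[w]\leq\delta(g-s-w)_++CK/w\quad\text{in }O .
\]
On the $j$th shell with $j>j_0$, \eqref{e.E1} gives $g-s\geq10a_j$, and so $w\leq\psi_j\leq g-s$. Finally $w\leq C$ on $D_{j_0}^+\supseteq(E^s)^+$. Hence $s+(w-C)_+$ is a competitor in \eqref{e.ext} for $(E^s,s)$ when $C_1$ is large.
\end{proof}

\begin{lem}\label{l.sum}
On $\G$,
\[
b(\emptyset,s_0)-V(y)\leq Ch_0,\qquad\sum_{s_0\leq s<G(y)}\big(b(E^s,s)-V(y)\big)\leq Ch_0^2\log R .
\]
\end{lem}

\begin{proof}
The function $\max\{W_{\emptyset,s_0},\,s_0+2h_0+\phi_{h_0}\}-3h_0-K'/(\delta h_0)$ is admissible. This gives the first bound.

For the second, let $z_s:=V_{E^s}\wedge_1(s-2)$ on $E^s$ and $z_s:=s-2$ elsewhere. By \eqref{e.E1}, $z_s=s-2$ near $\partial E^s$. The function
\[
w_s:=z_s+W_{E^s,s}-s
\]
equals $z_s$ near $E^s$, and equals $W_{E^s,s}-2$ near the closure of $Q\setminus E^s$. Moreover, on $E^s$ we have $z_s=V_{E^s}$ except where $s-3\leq z_s\leq s-2$. Hence $w_s$ is $L$-Lipschitz, $w_s\leq g$, and
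\[
\N[w_s]\leq\delta(g-w_s)+\frac{CK}{1+|w_s-s|}\quad\text{in }O .
\]
If $G(x)\leq s$, then $w_s(x)\leq G(x)+C$ by \eqref{e.E2}. If $G(x)>s$, Lemma~\ref{l.barrier} applies. In both cases $|w_s(x)-s|\geq c|G(x)-s|-C$. The number $N:=G(y)-s_0$ of levels in the sum is at most $\min(CR,Ch_0^2)$, so
\[
\sum_{s_0\leq s<G(y)}\frac1{1+|w_s(x)-s|}\leq C\log R\quad\text{for all }x\in Q .
\]
By Lemma~\ref{l.calc}, $N^{-1}\big(\sum_sw_s-CK\delta^{-1}\log R\big)$ is admissible. Evaluate it at $y$, where $w_s(y)=b(E^s,s)-2$.
\end{proof}

\subsection{The fluctuations estimate}

\begin{proof}[Proof of Proposition~\ref{p.fluc}]
Stop the exploration at the first step $\nu$ with $y\in E_\nu$, and set
\[
b_n:=b(E_{n\wedge\nu},s_{n\wedge\nu}),\qquad Y_n:=\beta(E_{n\wedge\nu},s_{n\wedge\nu}),\qquad e_n:=b_n-V(y)+C\geq0 .
\]
For $n\geq\nu$ we have $b_n=Y_n=G(y)$. Choose a deterministic $\bar n\leq CR^d$ larger than $\nu$, and redefine $\F_{\bar n}:=\F(\Rd)$. By \eqref{e.cond}, $\E[b_n|\F_n]=Y_n$ for $n\leq\bar n$. With $\Delta_n:=\E[\,\cdot\,|\F_n]-\E[\,\cdot\,|\F_{n-1}]$, it follows that
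\begin{equation}\label{e.dec}
V(y)-\E V(y)=\sum_{n=1}^{\bar n}\Delta_n(Y_n-Y_{n-1})-\sum_{n=1}^{\bar n}\Delta_ne_n .
\end{equation}
For any filtration, any $k\geq2$ and any random variables $\zeta_n$, adapted or not,
\begin{equation}\label{e.burk}
\Big\|\sum_n\Delta_n\zeta_n\Big\|_{L^k}\leq k\,\Big\|\Big(\sum_n\zeta_n^2\Big)^{1/2}\Big\|_{L^k}.
\end{equation}
This is the dual of Burkholder's inequality $\|(\sum_n|\Delta_nZ|^2)^{1/2}\|_{L^{k'}}\leq(k-1)\|Z\|_{L^{k'}}$, where $k'=k/(k-1)$; see \cite{B}.

By Lemma~\ref{l.incr}, the increments of $Y$ are bounded by $C$, and are positive only when the level is raised. Also $Y$ stays in an interval of length $Ch_0^2$. So its total variation is at most $Ch_0^2$, and the first sum in \eqref{e.dec} has $L^k$ norm at most $Ckh_0$.

The sequence $e_n$ also increases only when the level is raised, and then by at most one. On $\G$, Lemma~\ref{l.sum} therefore gives
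\[
e_0^2+\sum_n|e_{n+1}^2-e_n^2|\leq2e_0^2+2\sum_n(e_{n+1}^2-e_n^2)_+\leq Ch_0^2\log R .
\]
Since $(a-a')^2\leq|a^2-a'^2|$ for $a,a'\geq0$, we deduce that on $\G$
\begin{equation}\label{e.var}
\sum_i(e_{n_{i+1}}-e_{n_i})^2\leq Ch_0^2\log R\quad\text{for every }n_1<n_2<\cdots .
\end{equation}
Write $e_n=e_0+\sum_{j\geq0}(e_{[n]_j}-e_{[n]_{j+1}})$, where $[n]_j:=2^j\lfloor2^{-j}n\rfloor$. There are at most $C\log R$ nonzero terms. For fixed $j$, the summand is constant on each dyadic block of length $2^j$, where it equals either zero or the increment of $e$ across the preceding block. The sums of the $\Delta_n$ over these blocks are the difference operators of a coarser filtration. Applying \eqref{e.burk} and \eqref{e.var} for each $j$, we get
\[
\Big\|\sum_n\Delta_n(e_n\mathbf 1_\G)\Big\|_{L^k}\leq Ckh_0(\log R)^{3/2}\leq Ck^3h_0 .
\]
Finally $e_n\leq CR$ always, so $\sum_n\Delta_n(e_n\mathbf 1_{\G^c})$ has $L^1$ norm at most $R^C\P[\G^c]$. Markov's inequality completes the proof.
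\end{proof}

\section{Bounded subsolutions near the critical level}\label{s.gauge}

\subsection{Crossing a slab}
For $x,y\in\Z^d$ with $x_1\neq y_1$, let $\Sl(x,y)$ be the open slab between the hyperplanes $\{z_1=x_1\}$ and $\{z_1=y_1\}$.

\begin{lem}\label{l.slab}
There is a deterministic $p_0$ with $|p_0|\leq C$ and the following property. Let $x,y$ be as above, $0<\eta\leq1$ and $k\geq2+|\log\eta|$. With probability at least $1-e^{-k}$ there is a $C$-Lipschitz $w$ on $\Rd$ with
\[
\N[w]\leq\eta\ \text{ in }\Sl(x,y),\qquad w(y)-w(x)\geq p_0\cdot(y-x)-Ck^3/\eta .
\]
\end{lem}

\begin{proof}[Proof for $d\geq2$]
Let $L$ be the Lipschitz bound in \eqref{e.wstar}. For $v\in\Z^d$ with $v_1\neq0$, set
\[
X(v,O):=\max\{w(v)-w(0):\ w\text{ is $L$-Lipschitz on }\Rd,\ \N[w]\leq0\text{ in }O\}
\]
and $\beta(v):=\essinf X(v,\Sl(0,v))$. Thus $|\beta(v)|\leq L|v|$. We claim that, for finite convex combinations,
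\begin{equation}\label{e.cycle}
\sum_i\theta_iv^i=0\qquad\text{implies}\qquad\sum_i\theta_i\beta(v^i)\geq-C .
\end{equation}
By compactness, $X(v,\Sl(0,v)\cap B_r)$ decreases to $X(v,\Sl(0,v))$ as $r\to\infty$. So there are bounded open sets $O_i\subseteq\Sl(0,v^i)$ such that each event $\{X(v^i,O_i)\leq\beta(v^i)+1\}$ has positive probability.

We place translates of these events around a large polygon. Let $\hat v^i:=v^i+\sgn(v^i_1)e_1$, $N_i:=\lfloor N\theta_i\rfloor$ and $z^i:=\sum_{j<i}N_j\hat v^j+\sqrt N\zeta^i$, with fixed vectors $\zeta^i$. The $i$th chain consists of the sets $z^i+l\hat v^i+O_i$, $0\leq l<N_i$, which are at mutual distance at least one. Since $d\geq2$, for generic $\zeta^i$ the distance between any two parallel chains tends to infinity with $N$. Two nonparallel chains come close only along a number of sets that is bounded in $N$. So, after deleting a bounded number of sets, all the others are at mutual distance at least one.

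By independence, with positive probability the translated events all occur on the remaining sets. On this event, add up the increments of $w_*$ along the chains and across the gaps between them, returning to the starting point. The gaps have total length at most $N+O(\sqrt N)$, so
\[
0\leq\sum_iN_i\big(\beta(v^i)+1+L\big)+LN+O(\sqrt N).
\]
Letting $N\to\infty$ proves \eqref{e.cycle}.

The convex envelope of $\beta$ is thus at least $-C$ at the origin, and it is at most $C$ on $B_1$. It has a subgradient $p_0$ at the origin with $|p_0|\leq C$, and $\beta(v)\geq p_0\cdot v-C$. This proves the lemma, even with probability one.
\end{proof}

\begin{proof}[Proof for $d=1$]
Let $p_0$ be a minimum point of $\barH$. After a shift of the momentum, a translation and a reflection, we may assume $p_0=0$ and $x=0<y$. Let $L$ bound $|Dv^\delta(\cdot,0)|$. For $\mu\geq0$, $i\in\Z$ and $h$ a power of two, set
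\[
X_\mu(i,h):=\max\{w(i+h)-w(i):\ w\text{ is $L$-Lipschitz},\ \N[w]\leq\mu\text{ in }(i+1,i+h)\}.
\]
This is subadditive in the interval and concave in $\mu$. Hence $\beta_h(\mu):=h^{-1}\E X_\mu(0,h)$ decreases, as $h\to\infty$, to a concave function $\beta(\mu)$. We have $X_0(0,h)\geq\limsup_{\delta\to0}(v^\delta(h,0)-v^\delta(0,0))$, and these differences are bounded and centered. So $\beta\geq0$ by Fatou's lemma.

We now glue. For $h\geq4$, let $\chi$ be the convolution of $(h-2)^{-1}\mathbf 1_{[1,h-1]}$ with a mollifier supported in $(0,1)$, and let $\chi_i:=\chi(\cdot-i)$. Then $\sum_i\chi_i=1$ and $\sum_i|\chi_i'|\leq C/h$. Let $w_i$ be a maximizer for $X_\mu(i,h)$, smoothed by Lemma~\ref{l.calc}(i), and define $w$ by $w'=\sum_i\chi_iw_i'$. Then $|w'|\leq L$ and $\N[w]\leq\mu+C/h$ in $\R$, and for every integer $N\geq1$,
\begin{equation}\label{e.glue}
w(N)-w(0)\geq\frac1h\sum_{0\leq i<N}\big(X_\mu(i,h)-C\big)-Ch .
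\end{equation}
Taking expectations gives $\beta(\mu+C/h)\geq\beta_h(\mu)-C/h$, which is trivial for $h<4$. Put $\gamma:=1+\beta(\eta)/\eta$. By concavity and $\beta(0)\geq0$,
\[
0\leq\beta_h(\eta)-\beta(\eta)\leq C\gamma/h .
\]
So $X_\eta(0,h)+X_\eta(h,h)-X_\eta(0,2h)$ takes values in $[0,Ch]$ and has mean at most $C\gamma$. Its first two terms are independent. The standard deviation $\sigma_h$ of $X_\eta(0,h)$ therefore satisfies $\sigma_{2h}\leq\sqrt2\sigma_h+C\sqrt{\gamma h}$, whence $\sigma_h^2\leq C\gamma h\log^2(2h)$.

Take $h\in[4/\eta,8/\eta)$, and let $N$ be the first multiple of $h$ above $y$. By Bernstein's inequality, with probability at least $1-e^{-k}$, for all $0\leq i<h$,
\[
\sum_{0\leq j<N/h}X_\eta(i+jh,h)\geq N\beta(\eta)-C(k^3\gamma N)^{1/2}-Ckh\geq-\eta N-Ck^3/\eta .
\]
Then \eqref{e.glue} gives $w$ with $\N[w]\leq C\eta$ and $w(y)-w(0)\geq-C\eta y-Ck^3/\eta$. Add a linear function of slope $C\eta$, and replace $(\eta,k)$ by $(\eta/C,Ck)$.
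\end{proof}

\emph{From now on we replace $H$ by $H(p_0+\cdot\,,\cdot)$, so that $p_0=0$.} This changes $\Lambda$ and $\xi$ by controlled amounts. It subtracts a linear function from each solution, up to a bounded error in the case of $m_\mu$, and so does not affect the theorems.

\subsection{Construction of the subsolutions}

\begin{prop}\label{p.gauge}
If $L\geq C$, $R\geq2$ and $k\geq C\log R$, then $\P[\G(Q_R,Ck^{12},k^6R)]\geq1-e^{-k}$.
\end{prop}

In this subsection $u$ is the solution of $u_t+\N[u]=0$ with $u(\cdot,0)=0$. We fix $L$ larger than its Lipschitz constant and that in Lemma~\ref{l.slab}. The proposition follows from the next two lemmas, applied with $T=R^2$ and with $2k$ in place of $k$, and a union bound.

\begin{lem}\label{l.fromu}
Let $T\geq1$ and $k\geq C+\log T$. Suppose that $u(x,s)\geq-k^6\sqrt s$ for all $x\in Q_R\cap\Z^d$ and all integers $1\leq s\leq T$. Then $\G(Q_R,Ck^{12},k^6\sqrt T)$ occurs.
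\end{lem}

\begin{proof}
For $h\leq10k^6$, take $\phi_h=0$. Otherwise let $s:=(h/2k^6)^2\in[25,T]$, $\theta:=s^{-1/2}$ and $\eta:=h/s$, and take $\phi_h:=U(\cdot,s)$ from \eqref{e.U}. Since $u\geq-h/2-C$ on $Q_R\times[0,s]$,
\[
-h\leq-h/2-C-\sqrt s\log s\leq\phi_h\leq C+h/25 .
\]
Hence $u(\cdot,s)+\eta s-\phi_h\geq h/4$, and $-\partial_sU\leq\sqrt s\,e^{-k^6/2}\leq\theta$. By \eqref{e.Usub}, $\N[\phi_h]\leq\eta+C\theta\leq Ck^{12}/h$.
\end{proof}

\begin{lem}\label{l.induct}
There is $C_0$ such that $\P[u(0,t)<-k^6\sqrt t\,]\leq e^{-k}$ for all integers $t\geq1$ and all $k\geq C_0\log(2+t)$.
\end{lem}

\begin{proof}
We use induction on $t$. The constants below do not depend on $C_0$, which is chosen last. Since $|u(0,t)|\leq Ct$, we may assume $t\geq ck^{12}$; this also starts the induction. Let $Q:=Q_{t^3}$. With $C_2,C_3$ large, set
\begin{gather*}
K:=Ck^{12},\qquad\delta:=k^8/t,\qquad h_0:=\sqrt{K/\delta}=Ck^2\sqrt t,\\
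\lambda:=C_2k^3h_0,\qquad\eta:=C_3(k^3\delta)^{1/2}.
\end{gather*}
For large $C_0$ we have $\delta\leq1$, $\lambda\leq h_0^2$ and $\eta\leq\min(1,\delta h_0)$. The induction hypothesis with $3k$ and Lemma~\ref{l.fromu} give $\P[\G(Q,K,h_0)^c]\leq t^Ce^{-3k}$.

\smallskip
\emph{Step 1. A critical width.} For $z,v\in\Z^d$ with $v_1\geq1$ and $|v|\leq2t^2$, let $V_{z,v}$ be the maximal function of \eqref{e.adm} on $z+Q$, with
\[
O=\Sl(z,z+v)\cap\intr(z+Q),\qquad g=\min\{L|\cdot-z|,\lambda\}.
\]
Let $M(v):=\E V_{0,v}(v)$. Apply Proposition~\ref{p.fluc} and Lemma~\ref{l.slab} with $3k$. Outside an event of probability $t^Ce^{-3k}\leq e^{-k}$, the following hold for all such $v$ and all lattice points $x,y,z\in B_{t^3}$ with $x_1\neq y_1$:
\begin{itemize}
\item $\G(z+Q,K,h_0)$ occurs;
\item $|V_{z,v}(z+v)-M(v)|\leq\lambda/6$;
\item the conclusion of Lemma~\ref{l.slab} holds for $(x,y)$.
\end{itemize}
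Fix such coefficients. We will show that $u(0,t)\geq-k^6\sqrt t$.

Among the $v$ with $M(v)\leq\lambda/3$, which include $e_1$, choose $v^*$ with the largest first coordinate. Call that coordinate $r$. We claim that, for $L$-Lipschitz $w$,
\begin{equation}\label{e.adv}
\N[w]\leq\eta\ \text{ in }\Sl(z,z+v^*)\qquad\text{implies}\qquad w(z+v^*)-w(z)\leq\lambda .
\end{equation}
Indeed, suppose $w(z)=0$. The function $w\wedge_{h_0}(\phi_{h_0}+\lambda-h_0)$ lies below $g$ and satisfies $\N\leq\delta h_0+C/h_0\leq2\delta h_0$ in $O$. After subtracting $2h_0$ it is admissible. Hence $\min\{w(z+v^*),\lambda-2h_0\}-3h_0\leq\lambda/2$, which gives \eqref{e.adv}.

\smallskip
\emph{Step 2. Test functions.} Let $x,y\in\Z^d\cap B_{t^2}$. In each of the following cases there is an $L$-Lipschitz $w$ with $\N[w]\leq2\eta$ in the part of the stated slab that lies in $B_{t^2}$.
\begin{enumerate}
\item[(I)] If $x_1\neq y_1$, the slab is $\Sl(x,y)$ and $w(y)-w(x)\geq-Ck^3/\eta$.
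\item[(II)] If $y_1-x_1>r$, the slab is $\Sl(x,y)$ and $w(y)-w(x)\geq(C_3^2/12-C)k^3/\eta$.
\item[(III)] If $|y_1-x_1|\leq r+1$, the slab is $\Sl(x-4v^*,y+4v^*)$ and $w(y)-w(x)\geq-8\lambda-Ck^3/\eta$.
\end{enumerate}
Here $C$ does not depend on $C_3$. Case (I) is Lemma~\ref{l.slab}. For (III), apply that lemma to $(x-4v^*,y+4v^*)$ and use \eqref{e.adv} eight times.

For (II), let $V:=V_{x,y-x}$. By the maximality of $r$ we have $V(y)\geq\lambda/6$, while $V(x)\leq0$. Since $\phi_{h_0}-2h_0$ is admissible, $V\geq-3h_0$, and so $\N[V]\leq2\delta\lambda$. Take the convex combination of $V$, with weight $\eta/(2\delta\lambda)$, and the function from (I). The contribution of $V$ to the increment is at least $\eta/(12\delta)=C_3^2k^3/(12\eta)$.

\smallskip
\emph{Step 3. Controlled paths.} Let $\ell(\cdot,y)$ be the Legendre transform of $H(\cdot,y)$. Since $u$ is Lipschitz, it solves the Bellman equation with controls restricted to a ball $|a|\leq C$, on which $\ell$ is bounded and Lipschitz in $y$. It is therefore the value function \cite{FS}:
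\[
u(0,t)=\inf_a\mathbf E\int_0^t\ell(a_s,X_s)\,ds,\qquad dX_s=-a_s\,ds+\Sigma(X_s)^t\,dB_s,\quad X_0=0 .
\]
Here $\mathbf E$ refers only to the Brownian motion $B$, and $a$ is progressively measurable.

Fix a control. Smooth the at most $t^C$ test functions by Lemma~\ref{l.calc}(i), and apply It\^o's formula to each while $X$ is in its domain. The martingale parts $Z$ satisfy $d\langle Z\rangle\leq C\,ds$. By the exponential martingale inequality, started at each integer time, outside an event of probability $2/t$ we have $\sup_{s\leq t}|X_s|\leq t^2/2$ and
\[
|Z_{s'}-Z_s|\leq\eta(s'-s)+Ck/\eta\quad\text{for all $Z$ and all }s<s'\leq t .
\]
On this event, since $a\cdot p\leq\ell(a,\cdot)+H(p,\cdot)$,
\begin{equation}\label{e.path}
\int_s^{s'}\ell(a_\sigma,X_\sigma)\,d\sigma\geq w(X_s)-w(X_{s'})-4\eta(s'-s)-Ck/\eta
\end{equation}
whenever, during $[s,s']$, the path stays in the slab of $w$ at distance at least one from its faces.

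\smallskip
\emph{Step 4. Decomposition into bridges.} We cut the path as Hammersley and Welsh \cite{HW} do for self-avoiding walks. Call an interval a \emph{bridge} if the first coordinate of $X$ attains its maximum and minimum over it at the two endpoints, and these differ by more than $r$.

If this coordinate has oscillation greater than $r$ on $[0,t]$, a global maximum and a global minimum delimit a bridge. Each of the two remaining intervals has an extremum at its inner endpoint. If its oscillation exceeds $r$, cut it at an opposite extremum, and continue. The process stops by uniform continuity. We obtain consecutive bridges, alternately ascending and descending, and at most two end intervals of oscillation at most $r$.

For each piece $[s,s']$, choose lattice points $y$ and $x$ within distance $C$ of $X_s$ and $X_{s'}$, respectively. For an end interval, take nearest points and use (III) in \eqref{e.path}. For a bridge, take them so that the piece lies in $\Sl(x,y)$ at distance at least one from the faces. Use (II) if it descends and (I) if it ascends.

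If $C_3$ is large, the gain from each descending bridge exceeds the constant losses on it and on an adjacent ascending bridge. At most one ascending bridge is left over. Summing,
\[
\int_0^t\ell(a_s,X_s)\,ds\geq-C\big(\lambda+\eta t+k^3/\eta\big)\geq-Ck^{11/2}\sqrt t .
\]
The exceptional event of Step 3 contributes at least $-C$ to the expectation. Hence $u(0,t)\geq-Ck^{11/2}\sqrt t\geq-k^6\sqrt t$ when $C_0$ is large.
\end{proof}

\section{Error estimates for the approximate cell problem}\label{s.cell}

\begin{proof}[Proof of Theorem~\ref{t.cell}]
Fix $p$ and write $v^\delta=v^\delta(\cdot,p)$ and $t:=1/\delta$. We may assume $t\geq C$. Take $L$ as in Proposition~\ref{p.gauge} and at least $1+|p|+\sup|Dv^\delta|$. For a cube $Q'$, let $p\cdot x+v_{Q'}(x)$ be the maximal function of \eqref{e.adm} on $Q'$, with $O=\intr Q'$ and $g(x)=p\cdot x$. Then $-Ct\leq v_{Q'}\leq0$, and $v_{Q'}$ is nonincreasing in $Q'$.

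Let $Q:=Q_R$ with $R:=2\lceil Ct\log t\rceil$, and set
\[
a=a(\delta):=\E v_Q(0)\leq0,\qquad\Er_1:=Ck^9\sqrt t .
\]
By Propositions~\ref{p.fluc} and~\ref{p.gauge}, applied with $3k$, with probability at least $1-e^{-2k}$,
\begin{equation}\label{e.good}
|v_{z+Q}(z)-a|\leq\Er_1\quad\text{for all }z\in\Z^d\cap B_{2t^5}.
\end{equation}

\emph{Step 1.} We claim that \eqref{e.good} implies, in $B_{t^4}$,
\begin{equation}\label{e.two}
v^\delta\geq a-2\Er_1,\qquad\text{and}\qquad v^\delta\leq a+2\Er_1\ \text{ if }a\leq-2\Er_1 .
\end{equation}
The first bound holds because $v^\delta(z)\geq v_{z+Q}(z)-1$ by comparison.

For the second, take a cube $Q'\supseteq B_{2t^5}+Q$. Then $v_{Q'}\leq a+\Er_1+C\leq-1$ in $B_{t^5}$. Fix $x_0\in B_{t^4}$, and let $M$ be the maximum over $Q'$ of $v^\delta-\delta\langle\cdot-x_0\rangle-v_{Q'}$. Set
\[
v:=v^\delta-\delta\langle\cdot-x_0\rangle-M+1 .
\]
Suppose $M$ exceeds a large constant. Then $\N[p\cdot x+v]\leq-\delta v$. Where $v>v_{Q'}$ we have $|x-x_0|\leq Ct^2$, and hence $v\leq v_{Q'}+1\leq0$. So $p\cdot x+\max(v,v_{Q'})$ is admissible, which contradicts maximality. Thus $M\leq C$, and \eqref{e.two} follows. For any value of $a$, it gives
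\begin{equation}\label{e.trunc}
|\min\{v^\delta(0),0\}-a|\leq2\Er_1 .
\end{equation}

\emph{Step 2.} We identify $a$. By \eqref{e.two}, $v^\delta+a-2\Er_1$ is a subsolution in $B_{t^4}$ of the equation for $v^{\delta/2}$. If $a\leq-2\Er_1$, then $v^\delta+a+2\Er_1$ is a supersolution. By comparison,
\[
|\min\{v^{\delta/2}(0),0\}-2a(\delta)|\leq5\Er_1 .
\]
Take $k=C\log t$. The events \eqref{e.good} for $\delta$ and $\delta/2$ have a common point, so
\[
\big|\delta a(\delta)-\tfrac\delta2a(\tfrac\delta2)\big|\leq C\sqrt\delta\,|\log\delta|^9 .
\]
By \eqref{e.trunc}, Proposition~\ref{p.known}(i) and $\barH\geq0$, we have $\delta a(\delta)\to-\barH(p)$. Summing over dyadic scales,
\begin{equation}\label{e.bias}
|a(\delta)+t\barH(p)|\leq C\sqrt t\log^9t .
\end{equation}
The theorem follows from \eqref{e.trunc} and \eqref{e.bias}.
\end{proof}

The rest of the paper uses randomness only through the following consequence.

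\begin{prop}\label{p.corr}
Let $t\geq C$, $k\geq C\log t$, $\Er:=Ck^9\sqrt t$ and $\eta:=\Er/t$, and assume $\eta\leq1$. With probability at least $1-e^{-k}$, for every $|p|\leq\xi$ there is a $C$-Lipschitz $w_p$ on $B_{t^3}$ with
\[
|w_p-p\cdot x|\leq\Er,\qquad\N[w_p]\leq\barH(p)+\eta,
\]
and such that also $\N[w_p]\geq\barH(p)-\eta$ if $\barH(p)\geq\eta$.
\end{prop}

\begin{proof}
Up to a change of constants, it suffices to treat the points of a $t^{-3}$-net, and we may assume \eqref{e.good} for each of them. If $a\leq-2\Er_1$, take $w_p:=p\cdot x+v^\delta$ and use \eqref{e.two} and \eqref{e.bias}.

Otherwise $\barH(p)\leq C\delta\Er_1\leq\eta/2$, and only a subsolution is needed. Since $z+\frac12Q\subseteq x+Q$ for $x\in z+\frac12Q$, \eqref{e.good} gives $-4\Er_1\leq v_{z+Q/2}\leq0$ on the whole cube, for lattice points $z\in B_{t^4}$. Take
\[
w_p(x):=p\cdot x+\max\big\{v_{z+Q/2}(x)-6\delta\Er_1\langle x-z\rangle:\ z\in\Z^d,\ x\in z+\tfrac12Q\big\}.
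\]
A term with $|x-z|\geq t$ never attains the maximum. So $w_p$ is locally a maximum of functions satisfying $\N\leq C\delta\Er_1$.
\end{proof}

\section{Error estimates for the time dependent problem}\label{s.time}

This section is deterministic. We assume the conclusion of Proposition~\ref{p.corr}, and a \emph{subsolution} is a function $U(x,s)$ with $\partial_sU+\N[U]\leq0$.

Let $P\subseteq\overline B_\xi$ be compact, $y\in B_{t^2}$ and $S\in[0,t]$. There is a $C$-Lipschitz subsolution $W$ such that
\begin{equation}\label{e.cone}
\Big|W(x,s)-\min_{p\in P}\big(p\cdot(x-y)+(S-s)\barH(p)\big)\Big|\leq C\Er\quad\text{in }B_{t^3}\times[0,t].
\end{equation}
To construct it, take the logarithmic minimum, with $\theta=\eta$, of the functions $w_p-p\cdot y+(S-s)\barH(p)$ over a $t^{-3}$-net of $P$, and subtract $C\eta s$. The bound holds because $\eta^{-1}\log t\leq\Er$.

These functions will give the lower bound. For the upper bound we compare with a single $w_p$ on each of $O(\log t)$ time intervals. On each interval we take for $p$ the centroid of the set of nearly optimal momenta.

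\begin{lem}\label{l.upper}
Let $P\subseteq\overline B_\xi$ be compact and convex, let $z\in\Rd$, and set
\[
\bl(x,s):=\max_{p\in P}\big(p\cdot(x-z)-s\barH(p)\big).
\]
Let $U$ be a Lipschitz subsolution on $B_{t^3}\times[1,t]$ with $|DU|\leq C$, and with $U\leq\bl$ for $1\leq s\leq2$. Assume that $U$ is nonincreasing in $s$, or that $\barH\geq\eta$ on $P$. Then $U\leq\bl+C\Er\log t$ in $\overline B_t\times[1,t]$.
\end{lem}

\begin{proof}
Let $\vartheta:=1/(4d+4)$. It suffices to prove the following for $y\in B_{t^2}$, $2\leq S\leq t$, $s:=(1-\vartheta)S$ and $\lambda\geq0$, and to iterate it $C\log t$ times:
\begin{equation}\label{e.step}
U(\cdot,s)\leq\bl(\cdot,s)+\lambda\ \text{ in }B(y,Ct)\quad\text{implies}\quad U(y,S)\leq\bl(y,S)+\lambda+C\Er .
\end{equation}
Let $\gamma:=C_4\Er$ with $C_4$ large, let $\Gamma:=\gamma/\vartheta$, and set
\[
F(p):=\bl(y,S)-p\cdot(y-z)+S\barH(p),\qquad J_x(p):=p\cdot(x-y)+\vartheta S\barH(p).
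\]
Then $F$ is convex, $\min_PF=0$, $J_x-\vartheta F$ is affine, and
\[
\bl(x,s)=\bl(y,S)+\max_P(J_x-F).
\]
Let $P':=\{p\in P:F(p)\leq\Gamma\}$, and let $\bar p$ be its centroid in its affine hull. By Minkowski's classical bound for centroids, $\bar p-(p-\bar p)/d\in P'$ for all $p\in P'$.

\smallskip
\emph{Step 1.} We claim that, for every $x$,
\begin{equation}\label{e.geom}
\min_{P'}J_x\geq J_x(\bar p)-\gamma\qquad\text{implies}\qquad\bl(x,s)\leq\bl(y,S)+J_x(\bar p)+\Gamma .
\end{equation}
Let $\alpha$ be the affine function $J_x-\vartheta F$ minus its value at $\bar p$. On $P'$ we have $\alpha\geq-2\gamma$, and hence $\alpha\leq2d\gamma$. So $\osc_{P'}\alpha\leq\Gamma/2$. Let $p^*\in P$ be a zero of $F$. For $p\in P\setminus P'$, the point $p^*+(\Gamma/F(p))(p-p^*)$ lies in $P'$. It follows that $\alpha\leq(\Gamma+F)/2$ on all of $P$. Therefore
\[
J_x-F\leq J_x(\bar p)+\alpha-(1-\vartheta)F\leq J_x(\bar p)+\Gamma\quad\text{on }P,
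\]
which proves \eqref{e.geom}.

\smallskip
\emph{Step 2.} Suppose $\barH(\bar p)<\eta$, so that $U$ is nonincreasing. We have $J_y\geq0$ and $J_y(\bar p)\leq\Er\leq\gamma$. Thus \eqref{e.geom} applies at $x=y$, and \eqref{e.step} follows from $U(y,S)\leq U(y,s)$.

Suppose now that $\barH(\bar p)\geq\eta$. Let $W$ be given by \eqref{e.cone} for $P'$, and set
\[
\widetilde U:=\big(U-\lambda-\bl(y,S)-\Gamma\big)\wedge_\Er(W+\gamma).
\]
This is a subsolution up to an error $C/\Er\leq C\eta$. For $x\in B(y,Ct)$ we have $\widetilde U(x,s)\leq J_x(\bar p)+C\Er$: use the first entry if the hypothesis of \eqref{e.geom} holds at $x$, and the second if it fails. Compare $\widetilde U$ with
\[
(x,\sigma)\mapsto w_{\bar p}(x)-\bar p\cdot y+(S-\sigma)\barH(\bar p),
\]
which is a supersolution up to an error $\eta$. We get $\widetilde U(y,S)\leq C\Er$, with $C$ independent of $C_4$. On the other hand, $W(y,S)+\gamma\geq(C_4-C)\Er$. For large $C_4$, the first entry of $\widetilde U$ is therefore at most $C\Er$ at $(y,S)$. This is \eqref{e.step}.
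\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.time}]
Rescale so that $\ep=1$ and the horizon is $t:=T/\ep$. Write $u$ and $\overline u$ for the solutions of the heterogeneous and the homogenized problem. We must bound the errors by $C\Er\log t$. This is trivial unless $t\geq C$ and $\eta\leq1$, and it is trivial at times $S\leq1$. Mollifying $g$ at unit scale changes both solutions by at most $C$, so we may assume that $u$ is $C$-Lipschitz. After enlarging $\xi$, we may also assume $|Dg|\leq\xi-1$. The Hopf--Lax formula can then be written as
\begin{equation}\label{e.HL}
\overline u(y,S)=\min_z\Big\{g(z)+\max_{|p|\leq\xi}\big(p\cdot(y-z)-S\barH(p)\big)\Big\}.
\end{equation}
Fix $(y,S)\in B_t\times[1,t]$ and a minimizer $z$.

(i) Let $W$ be given by \eqref{e.cone} for $P=\overline B_\xi$. By \eqref{e.HL}, $\overline u(y,S)+W(\cdot,0)\leq g+C\Er$. Comparison gives $u(y,S)\geq\overline u(y,S)-C\Er$. Since $\overline u$ is nonincreasing in time, the same bound holds for $\min_{\sigma\leq S}u(y,\sigma)$.

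Next take $U$ from \eqref{e.U}, with $\theta=t^{-1/2}$ and with $0$ in place of $\eta$. By \eqref{e.Usub}, the function $U-C\theta s-g(z)-C$ satisfies the hypotheses of Lemma~\ref{l.upper} with $P=\overline B_\xi$. Hence
\[
\min_{\sigma\leq S}u(y,\sigma)\leq U(y,S)+\sqrt t\log t\leq\overline u(y,S)+C\Er\log t .
\]

(ii) If $H\geq0$, then $u(y,\sigma)+C(1+|x-y|^2+C(s-\sigma))^{1/2}$ is a supersolution for $s>\sigma$ that lies above $u$ at $s=\sigma$. So $u(y,S)\leq u(y,\sigma)+C\sqrt t$ for all $\sigma\leq S$, and (i) applies.

(iii) Let $p:=D\overline u(y,S)$ and $\kappa:=\barH(p)\leq C$. Only the upper bound remains. If $\kappa\leq2\eta$, it follows from $|u-\overline u|\leq Ct$. Otherwise $\barH\geq\eta$ on $P:=\overline B(p,c\kappa)\subseteq\overline B_\xi$.

For our fixed $z$, the expression in braces in \eqref{e.HL} is a convex function of $y$ that touches $\overline u(\cdot,S)$ from above. So $p$ is a subgradient of it and attains the maximum. Thus
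\[
\bl(y,S)=p\cdot(y-z)-\kappa S=\overline u(y,S)-g(z),\qquad\bl(x,0)=p\cdot(x-z)+c\kappa|x-z| .
\]
With $\alpha:=c\kappa/(2\xi)$, Lemma~\ref{l.upper} applies to
\[
\alpha\big(u-g(z)\big)+(1-\alpha)\big(w_p-p\cdot z-(\kappa+\eta)s\big)-C\Er .
\]
At $(y,S)$ it gives $\alpha(u-\overline u)\leq C\Er\log t$.
\end{proof}

\section{Error estimates for the metric problem}\label{s.metric}

\subsection{The proof of Theorem~\ref{t.metric}}
Recall that $\barH_*=0$. Take $t:=C\tau\geq|y|$, and take $\xi$ large in terms of $\mu_0$. Since $|m_\mu(y,0)|+|\mm_\mu(y)|\leq C(1+|y|)$, the theorem is trivial unless $\eta=\Er/t\leq c\mu$. We assume this, together with the conclusion of Proposition~\ref{p.corr}. The map $\nu\mapsto\mm_\nu(y)$ is concave and nondecreasing on $[0,\infty)$. Its slope on $[\mu/2,\infty)$ is therefore at most $C|y|/\mu\leq t$.

\smallskip
\emph{Upper bound.} By Proposition~\ref{p.known}(iii), $w:=\max\{m_\mu(\cdot,0),w_*+C\}$ equals $w_*+C$ on $B_3$. So it is $C$-Lipschitz, and $\N[w]\leq\mu$. Apply Lemma~\ref{l.upper} to $w(x)-\mu s-C$, with $z=0$ and $P=\overline B_\xi$. By the minimax theorem,
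\begin{align*}
m_\mu(y,0)-C\Er\log t&\leq\min_{0\leq s\leq t}\ \max_{|p|\leq\xi}\big(p\cdot y+s(\mu-\barH(p))\big)\\
&=\max_{|p|\leq\xi}\big(p\cdot y-t(\barH(p)-\mu)_+\big)\leq\mm_\mu(y).
\end{align*}

\emph{Lower bound.} Let $\mu':=\mu-C_5\eta\geq\mu/2$, with $C_5$ large. Choose $p$ with $\barH(p)\leq\mu'$ and $p\cdot y=\mm_{\mu'}(y)\geq\mm_\mu(y)-C_5\Er$. We extend $w_p$ to $\Rd$. Take $M:=Ct$ with $|w_p-w_*|\leq M$ on $\overline B_t$. Take $\Phi\in C^2(\R)$ equal to the identity on $[-M,M]$, with $0\leq\Phi'\leq1$, $|\Phi|\leq2M$ and $|\Phi''|\leq C/t$. The function
\[
w:=\max\big\{w_*+\Phi(w_p-w_*)-\eta\langle x\rangle,\ w_*-3M\big\}
\]
equals $w_*-3M$ for $|x|\geq5M/\eta$, and $5M/\eta<t^3$. So it extends to $\Rd$. By Lemma~\ref{l.calc}, $\N[w]\leq\mu'+C\eta\leq\mu$. Therefore
\[
m_\mu(y,0)\geq w(y)-\max_{\overline B_1}w\geq p\cdot y-C\Er\geq\mm_\mu(y)-C\Er .
\]
Since $\Er\log t\leq Ck^{10}\sqrt\tau$, the proof is complete.\qed

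\subsection{Optimality of the exponents}\label{ss.sharp}
As in \cite{QSTY}, constant coefficients already give lower bounds. Let $A=I$ and
\[
H(p)=\kappa(1+p_1)_++(|p|-1)_+^q,\qquad0\leq\kappa\leq1 .
\]
The hypotheses hold uniformly in $\kappa$, and $\barH=H$, $\barH_*=0$.

For Theorem~\ref{t.time}, take $\kappa=0$ and $g(x)=-\min(|x_1|,1)$. Then $u=g$, while $u^\ep$ solves $u^\ep_t=\ep\Delta u^\ep$. So $u^\ep(0,1)-u(0,1)\leq-c\sqrt\ep$, in every dimension.

For Theorem~\ref{t.metric}, let $d\geq2$, $\mu=\kappa>0$ and $y=Re_1$ with $R\geq1/\kappa$. Then $\mm_\mu(y)=0$. For small $c$, the function $\Psi(a,b):=\langle b\rangle+c\langle b\rangle^{-3}\sin a$ satisfies $\Psi_{bb}\geq|\Psi_a|+|\Psi_{aa}|$. Put $t:=R/\kappa\leq R^2$ and $w(x):=\frac14\sqrt t\,\Psi(x_1/R,x_2/\sqrt t)$. Then $|Dw|\leq1$ and
\[
\N[w]=\kappa+\frac1{4\sqrt t}\Big(\Psi_a-\Psi_{bb}-\frac t{R^2}\Psi_{aa}\Big)\leq\mu .
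\]
Hence $m_\mu(y,0)-\mm_\mu(y)\geq c(|y|/\mu)^{1/2}-1$. This covers the whole range $|y|\geq1/\mu$ in which the scale $\sqrt\tau$ is below the trivial bound $|y|$.

In dimension one, take $A=0$ and $H=|p/a(y)|^q$ with $a$ positive and random. Then $m_\mu(y,0)=\mu^{1/q}\int_1^ya$ for $y>1$, and the central limit theorem shows that the power of $|y|$ is again optimal.

\end{document}
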